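\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\G{\mathcal G}
\def\Z{\mathcal Z}
\def\Res{\mathcal R}
\def\hs{\hat\sigma}

\begin{document}

\title{Turning point principle for boson stars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Boson stars are standing waves of the Einstein--Klein--Gordon system. Since the work of Gleiser--Watkins and Lee--Pang in 1989, their radial stability has been inferred from a turning point principle: one growing mode appears or disappears at each extremum of the mass, according to the direction in which the family turns, and nowhere else. We prove such a principle for nodeless stars and a class of convex potentials that includes the free massive field and the quartic self-interaction. It holds along a curve of stars that starts at Minkowski space and reaches every central amplitude. No nondegeneracy is assumed: we give a rule for passing through secondary bifurcations, and for counting their neutral modes, under which the principle persists. For almost every potential these degeneracies are absent. We also show that every nodeless star of large central amplitude $a$ has at least $(\sqrt3/\pi-o(1))a^2$ growing modes.
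\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the turning point principle for spherically symmetric boson stars in general relativity, which we prove in the form of Theorems~\ref{T:TPP} and~\ref{T:GEN}. For these objects the principle goes back to Gleiser and Watkins~\cite{GW} and Lee and Pang~\cite{LP}. It predicts the number of radial growing modes of a star from the shape of the curve of equilibria alone. To our knowledge it has so far rested on formal arguments and numerical computation.

For fluid stars the principle is a theorem of Had\v zi\'c and Lin~\cite{HL}, and we start from their idea. The linearized flow is a separable Hamiltonian system. Its growing modes are therefore counted by the Morse index of a static operator, corrected by a winding index, and this count can be followed along the family from the Newtonian limit. For fluids the family is supplied by an initial value problem and is automatically a smooth curve. A boson star instead solves a nonlinear eigenvalue problem. Uniqueness is not known, and at a secondary bifurcation the number of growing modes could change with no turning point. The main new step is to show that at any such point one can switch branches so that the principle remains true.

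We consider a complex scalar field $\Phi$ on a spacetime with metric $\mathbf g$, in units where
\[
G_{\alpha\beta}=2\operatorname{Re}(\partial_\alpha\bar\Phi\,\partial_\beta\Phi)
-\mathbf g_{\alpha\beta}\big(\partial^\gamma\bar\Phi\,\partial_\gamma\Phi+U(|\Phi|^2)\big),
\qquad \Box_{\mathbf g}\Phi=U'(|\Phi|^2)\Phi .
\]
The potential is subject to two assumptions.
\begin{enumerate}
\item[(U1)] $U$ is real analytic near $[0,\infty)$, $U(0)=0$, $U'(0)=1$, and $U''\ge0$ on $[0,\infty)$.
\item[(U2)] $U'(g)/U(g)\to0$ as $g\to\infty$.
\end{enumerate}
These cover the mini-boson stars of Kaup~\cite{Kaup} and Ruffini--Bonazzola~\cite{RB}, for which $U(g)=g$. They also cover the stars of Colpi--Shapiro--Wasserman~\cite{CSW}, for which $U(g)=g+\Lambda g^2$ with $\Lambda>0$.

In spherical symmetry we write
\[
\mathbf g=-\sigma^2A\,dt^2+A^{-1}dr^2+r^2d\Omega^2,\qquad A=1-\frac{2m}r,\qquad S:=\sigma A .
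\]
With $\Pi=\partial_t\Phi/S$ and $K=|\Pi|^2+|\Phi'|^2$, the field equations reduce to
\begin{gather}
\sigma=\exp\Big(-\int_r^\infty \tilde rK\,d\tilde r\Big),\qquad
2\sigma m=\int_0^r\sigma(K+U)\,\tilde r^2d\tilde r, \label{E:METRIC}\\
\partial_t\Phi=S\Pi,\qquad \partial_t\Pi=r^{-2}(r^2S\Phi')'-\sigma U'\Phi . \label{E:EVOL}
\end{gather}
A consequence of~\eqref{E:METRIC} that we use often is
\begin{equation}\label{E:RS}
(rS)'=\sigma(1-r^2U).
\end{equation}
The ADM mass and the charge,
\[
M=\frac12\int_0^\infty\sigma(K+U)\,r^2dr,\qquad Q=\int_0^\infty\operatorname{Im}(\bar\Phi\Pi)\,r^2dr,
\]
are conserved. An integration by parts gives $\delta M=\frac12\int(S\,\delta K+\sigma\,\delta U)r^2dr$. Thus $M$ is the Hamiltonian of~\eqref{E:EVOL}, as in~\cite{Unruh}.

A standing wave has the form $(\Phi,\Pi)=e^{i\omega t}(f,ih)$ with $z=(f,h)$ real. It is a critical point of $M-\omega Q$, that is, a zero of
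\begin{equation}\label{E:RES}
\Res(z,\omega):=\nabla M-\omega\nabla Q=
\Big(-r^{-2}(r^2Sf')'+\sigma U'(f^2)f-\omega h,\ \ Sh-\omega f\Big).
\end{equation}
Gradients refer to the inner product $(\cdot,\cdot)$ of $L^2(r^2dr)$. In particular $\nabla Q=(h,f)$.

\begin{definition}[Function spaces and ground states]
All functions are real and radial on $\R^3$. We put $Y_0=L^2\cap C_0$ and
\[
X=H^1\times L^2,\qquad \X=\{f\in Y_0:\Delta f\in Y_0\}\times Y_0,\qquad \Y=Y_0\times Y_0 .
\]
A \emph{ground state} is a zero $(z,\omega)\in\X\times(0,1)$ of $\Res$ with $f>0$ and $A>0$. Its \emph{central amplitude} is $a=f(0)$. The set of all ground states is denoted by $\G$.
\end{definition}

Ground states are smooth. Since $\omega<1$, the functions $f,h$ and their derivatives decay exponentially. Along any arc in $\G$ we have $dM=\omega\,dQ$, so $M$ and $Q$ increase and decrease together.

Substitute $(\Phi,-i\Pi)=e^{i\omega t}(z+u+iv)$ in~\eqref{E:METRIC}--\eqref{E:EVOL}, with $u,v\in X$. The metric does not depend on $v$ to first order, and the linearized system has the separable Hamiltonian form
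\begin{equation}\label{E:LIN}
\partial_tu=-JL_-v,\qquad \partial_tv=JL_+u,\qquad J(u_1,u_2)=(u_2,u_1).
\end{equation}
Here $L_+=\partial_z\Res$ is the Hessian of $M-\omega Q$ in real directions, and
\begin{align}
\langle L_-v,v\rangle&=\int\big[S(v_1'^2+v_2^2)+\sigma U'v_1^2-2\omega v_1v_2\big]r^2dr\notag\\
&=\int S\Big[f^2\big((v_1/f)'\big)^2+\big(v_2-\omega v_1/S\big)^2\Big]r^2dr. \label{E:LMINUS}
\end{align}
We write $n^-(L)$ for the largest dimension of a subspace on which $\langle L\cdot,\cdot\rangle$ is negative definite. We shall use the following case of a theorem of Lin and Zeng.

\begin{proposition}[{\cite[Section 2]{LZ}}]\label{P:LZ}
Let $X$ be a real Hilbert space and let $B:X^*\supset D(B)\to X$ be closed and densely defined. Let $L_\pm:X\to X^*$ be bounded, symmetric, and coercive up to compact operators, with $L_-\ge0$. Then the system $\partial_tu=BL_-v$, $\partial_tv=-B'L_+u$ generates a $C^0$ group with an invariant splitting $X\times X=E^u\oplus E^c\oplus E^s$. The spaces $E^u$ and $E^s$ are spanned by eigenvectors with positive and negative eigenvalues respectively. Growth on $E^c$ is at most polynomial, and
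\[
\dim E^u=\dim E^s=n^-\big(L_+|_{\overline{\operatorname{Ran}(BL_-)}}\big).
\]
\end{proposition}

This applies to~\eqref{E:LIN} by Lemma~\ref{L:FRED}. We call $n^u=\dim E^u$ the \emph{number of growing modes}. A star with $n^u=0$ is \emph{spectrally stable}.

\begin{definition}[Exceptional stars]
A \emph{neutral mode} of a ground state is a nonzero element of
\[
\Z=\{u\in X:\ L_+u=0,\ (\nabla Q,u)=0\}.
\]
It is a static perturbation that changes neither the frequency nor the charge. A ground state with a neutral mode is called \emph{exceptional}.
\end{definition}

We shall see that $\dim\Z\le1$, and that $\G$ is an analytic curve near each non-exceptional star. Secondary bifurcations can therefore occur only at exceptional stars.

\begin{definition}[Winding index]
At a non-exceptional star let $\kappa$ be a regular parameter on $\G$. Then $\frac{dQ}{d\kappa}$ and $\frac{d\omega}{d\kappa}$ do not both vanish, since otherwise $\frac{dz}{d\kappa}$ would be a neutral mode. Following~\cite{HL}, we set
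\[
i=\begin{cases}1&\text{if }\frac{dQ}{d\kappa}\frac{d\omega}{d\kappa}<0\ \text{ or }\ \frac{dQ}{d\kappa}=0,\\[2pt]
0&\text{if }\frac{dQ}{d\kappa}\frac{d\omega}{d\kappa}>0\ \text{ or }\ \frac{d\omega}{d\kappa}=0.\end{cases}
\]
\end{definition}

\begin{theorem}\label{T:INDEX}
Assume {\rm(U1)--(U2)}.
\begin{enumerate}
\item[(i)] Every non-exceptional ground state has exactly $n^u=n^-(L_+)-i$ growing modes.
\item[(ii)] For each sufficiently small $a>0$ there is exactly one ground state with central amplitude $a$, and it is spectrally stable.
\item[(iii)] For each $\delta>0$, every ground state with sufficiently large central amplitude satisfies
\[
n^u\ge\Big(\frac{\sqrt3}{\pi}-\delta\Big)a^2 .
\]
\end{enumerate}
\end{theorem}

To describe the direction of a turn, we draw a curve of stars with $\omega$ on the horizontal axis and $Q$ on the vertical axis. Near a strict extremum of $Q$, consider two stars of equal charge, one before and one after the extremum, with frequencies $\omega_-$ and $\omega_+$. The turn is \emph{counter-clockwise} if all such pairs have $\omega_+<\omega_-$ in the case of a maximum, or $\omega_+>\omega_-$ in the case of a minimum. It is \emph{clockwise} if the reverse inequalities hold. This definition also makes sense at cusps.

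\begin{theorem}[Turning point principle]\label{T:TPP}
Assume {\rm(U1)--(U2)}. There is a continuous curve $(0,\infty)\ni\kappa\mapsto(z_\kappa,\omega_\kappa)\in\G$ with $a\to0$ as $\kappa\to0$ and $a\to\infty$ as $\kappa\to\infty$. Outside a closed discrete set $\mathcal D$ it is an injective analytic immersion. On the complement of $\mathcal D$ there is an integer-valued function $\nu$, given by Definition~\ref{D:NU}, such that
\[
\nu=n^u\ \text{ at non-exceptional stars},\qquad \nu\in\{n^u,n^u+1\}\ \text{ at exceptional stars},
\]
and the following hold.
\begin{enumerate}
\item[(i)] The function $\nu$ is constant on each interval on which $M$ is strictly monotone. At each strict local extremum of $M$ the curve turns either counter-clockwise, and $\nu$ increases by one, or clockwise, and $\nu$ decreases by one.
\item[(ii)] There is a largest $\kappa_1\in(0,\infty)$ such that $M$ is strictly increasing on $(0,\kappa_1]$. All stars with $\kappa\le\kappa_1$ are spectrally stable. If $\kappa_1$ is a strict local maximum, then $\nu=1$ immediately after it.
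\item[(iii)] As $\kappa\to\infty$ we have $n^u\to\infty$, and $M$ has local extrema at arbitrarily large $\kappa$.
\end{enumerate}
Statement {\rm(i)} also holds for $n^u$, outside a discrete set, along every arc of non-exceptional ground states.
\end{theorem}

\begin{remark}
In the $(Q,M)$ plane each strict extremum is a cusp. Since $dM=\omega\,dQ$, part {\rm(i)} says that $\nu$ is larger by one on the sheet of larger mass.
\end{remark}

Exceptional stars can be removed by an arbitrarily small change of the potential.

\begin{theorem}[Generic potentials]\label{T:GEN}
Let $U$ satisfy {\rm(U1)--(U2)} and put
\[
U_\alpha(g)=U(g)+\sum_{k\ge2}\alpha_k\frac{g^k}{(2k)!},\qquad 0<\alpha_k<\delta,
\]
where $\delta>0$ is arbitrary. Each $U_\alpha$ satisfies {\rm(U1)--(U2)}. For almost every $\alpha$, with respect to the product of the uniform measures, no ground state is exceptional. For these $\alpha$ the curve of Theorem~\ref{T:TPP} is a whole connected component of $\G$ and is an analytic curve. The mass has infinitely many extrema on it, all strict. Outside a discrete set, $n^u$ equals the number of preceding counter-clockwise extrema minus the number of preceding clockwise extrema.
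\end{theorem}

\begin{remark}[What is not proved]
Theorems~\ref{T:INDEX} and~\ref{T:TPP} hold for $U(g)=g$ with no further hypothesis. For a prescribed potential, however, we do not exclude exceptional stars or arcs of constant mass. Part {\rm(i)} of Theorem~\ref{T:TPP} does not determine the change of $\nu$ across an arc of constant mass. Neither degeneracy is seen in the computed mini-boson star family. We also do not prove uniqueness beyond small amplitude, or that all turns are counter-clockwise. All our results concern linear, spherically symmetric perturbations.
\end{remark}

The spiralling family of mini-boson stars and the cusps of its mass--charge diagram were computed by Friedberg, Lee and Pang~\cite{FLP}. The onset of instability at the mass maximum was identified in~\cite{GW,LP}. It was observed in numerical evolutions by Seidel and Suen~\cite{SS} and interpreted through catastrophe theory in~\cite{KMS}. It continues to be tested numerically, see for example~\cite{HGTW}. On the rigorous side, Bizo\'n and Wasserman~\cite{BW} constructed mini-boson stars by shooting. The nonrelativistic ground state is well understood~\cite{Lieb,Len}, and~\cite{CS} contains recent work on nonrelativistic generalizations.

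For fluids, the separable Hamiltonian method was developed by Lin and Zeng~\cite{LZ} in the Newtonian case and by Had\v zi\'c, Lin and Rein~\cite{HLR} in the relativistic case. Besides~\cite{HL}, turning point principles have recently been obtained for liquid stars~\cite{Lam,HX}. The use of a self-similar core to prove instability at high redshift comes from~\cite{HLR}. We show that the core of a boson star of large amplitude behaves like a stiff fluid. We then count the negative directions there directly, without first proving that the curve spirals.

The relation between folds and Morse indices on a smooth branch is classical~\cite{Sorkin,Mad}, as is the role of $dQ/d\omega$~\cite{GSS}. In problems without a uniqueness theorem, the absence of secondary bifurcations is commonly taken as a hypothesis, see for instance~\cite{Lin}. Our global curve relies on analytic bifurcation theory in the manner of Dancer and Buffoni--Toland~\cite{BT}. Their curve follows the analytic continuation through a singular point, and in general this does not respect the turning point rule. We instead join branches that are neighbouring extrema of a reduced function of one variable. This resembles the cancellation of critical points in Morse theory, and the use of imperfect bifurcation diagrams for vortices in~\cite{LW}.

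\medskip\noindent
{\bf Plan of the paper.} Section~\ref{S:SPEC} begins with a priori bounds and the Newtonian limit. It then describes $\G$ near an arbitrary point, proves the jump lemma (Lemma~\ref{L:JUMP}), and treats large amplitudes. Theorems~\ref{T:INDEX} and~\ref{T:TPP} are proved in Section~\ref{S:PROOFS}, and Theorem~\ref{T:GEN} in Section~\ref{S:GEN}.

\section{Spectral analysis}\label{S:SPEC}

We assume (U1)--(U2) throughout. For a ground state we put
\[
g=f^2,\qquad e^{\mu}=\sigma\sqrt A,\qquad W=\omega e^{-\mu},\qquad p=Af'^2+W^2g-U,\qquad \rho=p+2U .
\]
Here $\rho$ is the energy density and $p$ the radial pressure. The static equations give
\begin{gather}
2m'=r^2\rho,\qquad \mu'=\frac1A\Big(\frac m{r^2}+\frac{rp}2\Big),\qquad
(r^2Sf')'=r^2\sigma(U'-W^2)f, \label{E:STATIC}\\
p'=-(\rho+p)\mu'-\frac4rAf'^2 . \label{E:TOV}
\end{gather}
By uniqueness for the regular initial value problem, a ground state is determined by the pair $(a,W(0))$.

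A dot will denote the derivative with respect to $x=\log r$. We introduce
\[
w=-\frac{rf'}f,\qquad c=\frac{1-r^2U}A=(\log rS)^{\textstyle\cdot},\qquad E=r^2h^2=\frac{r^2W^2g}A .
\]
Then
\begin{equation}\label{E:RIC}
\dot w=w^2-cw+\frac{r^2(W^2-U')}A,\qquad
(gw)^{\textstyle\cdot}=E-(c+w)gw-\frac{r^2gU'}A .
\end{equation}

\begin{lemma}\label{L:BOUNDS}
For every ground state $p>0$ on $(0,\infty)$, and $p,\rho,W,f$ are strictly decreasing. Moreover
\begin{equation}\label{E:BOUNDS}
A\ge\tfrac19,\qquad 2r^2g\le2r^2U\le r^2\rho\le3,\qquad |c|\le9,\qquad 0\le2gw\le r\mu'\le4 .
\end{equation}
\end{lemma}

\begin{proof}
At a zero $r_0>0$ of $p$ we have $\mu'>0$, and so $p'<0$. Hence $p(r_0)\le0$ would imply $p<0$ on $(r_0,\infty)$. But $\mu'>0$ for large $r$, so there $p$ decreases to zero. Thus $p>0$, $\mu'>0$ and $p'<0$.

Suppose that $f'>0$ on some maximal interval, which is bounded because $f$ decays. The function $r^2Sf'$ is positive in this interval and vanishes at its ends. Its derivative has the sign of $U'(g)-W^2$, which is increasing there. This is impossible, so $f'\le0$. Since $W$ is strictly decreasing, $f$ is not constant on any interval. Hence $f$ and $\rho=p+2U$ are strictly decreasing. It follows that $m/r^3$ is decreasing and that $r^2\rho\le6m/r\le3$.

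We next use Buchdahl's argument~\cite{Bu}. Equations~\eqref{E:STATIC}--\eqref{E:TOV} yield
\[
\Big(\frac{\sqrt A\,(e^\mu)'}r\Big)'=\frac{e^\mu}{\sqrt A}\Big[\Big(\frac m{r^3}\Big)'-\frac{2Af'^2}r\Big]\le0 .
\]
Therefore
\[
e^{\mu(r)}\ge\frac{\sqrt A\,(e^\mu)'}r\int_0^r\frac{\tilde r\,d\tilde r}{\sqrt{1-2m(r)\tilde r^2/r^3}}
=e^{\mu(r)}\frac{r\mu'\sqrt A}{1+\sqrt A}.
\]
Together with $r\mu'\ge(1-A)/(2A)$, this gives $A\ge1/9$ and $r\mu'\le4$. The bound on $c$ follows.

Finally, the same equations give $(r^2S\mu')'=r^2\sigma(2W^2g-U)$. Since $U$ is convex,
\[
\big(r^2S(\mu+g)'\big)'=r^2\sigma\big(2Af'^2+2gU'-U\big)\ge0 .
\]
Hence $2gw=-rg'\le r\mu'$.
\end{proof}

\begin{lemma}\label{L:COMPACT}
Fix $\bar a>0$. For a ground state with $a\le\bar a$ put $y=\sqrt a\,r$, $F(y)=f/a$ and $V(y)=(W^2-1)/a$. There are constants $C,\delta>0$, depending only on $\bar a$ and $U$, such that
\[
|F|+|F'|+|\Delta F|\le Ce^{-\delta y},\qquad |V|+(1+y^2)|V'|\le C,\qquad \delta\le\frac{1-\omega^2}a\le C,\qquad \omega\ge\delta .
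\]
The set $\G\cap\{\underline a\le a\le\bar a\}$ is compact for each $\underline a>0$.
\end{lemma}

\begin{proof}
The function $w\ge0$ is finite for all $r$. We use two elementary consequences of this. If $\dot w\ge w^2-9w-N$ on $[x_0,x_0+1]$, then $w(x_0)$ is bounded in terms of $N$. If $\dot w\ge w^2-9w+N$ on an interval of length $\log2$, then $N$ is bounded above by an absolute constant.

{\em Step 1: the centre.} The first fact and~\eqref{E:RIC} give $w\le C$ for $r\le1$. Also
\[
(\log\sigma)^{\textstyle\cdot}=E+gw^2=(gw)^{\textstyle\cdot}+(c+2w)gw+r^2gU'/A,\qquad \int gw\,dx\le a^2/2 .
\]
So $\sigma(1)\le C\sigma(0)$, and $W\ge W(0)/C$ for $r\le1$. The second fact now gives $W(0)\le C$. Consequently $p\le\rho\le Ca^2$, and $|V'|\le Cy$ by~\eqref{E:STATIC}. Since $0\le r^2(U'-1)\le Cr^2g\le C$, we have
\begin{equation}\label{E:RIC2}
\dot w\ge w^2-9w+y^2V/A-C .
\end{equation}
Applied on $1\le y\le2$, this shows that $V(0)\le C$. We also have $V(0)\ge0$, because $\Delta f(0)\le0$. Integrating the last equation of~\eqref{E:STATIC} gives $|F'|\le Cy$. Thus $F\ge1/2$ on a fixed interval, and $m\ge m_1\sqrt a$ for $y\ge1$, with a uniform constant $m_1>0$.

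{\em Step 2: the tail.} For $y\ge1$ we obtain $V'\le-2m_1W^2/y^2$. If $Y\ge1$ and $V(4Y)\ge0$, then $y^2V\ge m_1Y/2$ on $[Y,2Y]$. By~\eqref{E:RIC2} this is impossible for a large fixed $Y$. So $V(4Y)<0$. On $[4Y,8Y]$ either $W^2$ falls below $1/2$, or $V'\le-m_1/y^2$ throughout. In both cases $V\le-\delta_1$ for $y\ge8Y$, with a uniform $\delta_1>0$.

For $y\ge8Y$ the function $q=-F'/F=w/y$ satisfies
\[
q^2-10q-Cy^2\le q'\le q^2+8q/y-\delta_1 .
\]
It can neither blow up nor become negative. Hence $\sqrt{\delta_1}/2\le q\le Cy$ beyond a fixed radius. So $F$, $F'$ and $\rho/a^2$ decay exponentially, with uniform constants. It follows that $m\le C\sqrt a$, $|V'|\le C/(1+y^2)$ and $|\mu|\le Ca$. The remaining bounds follow from~\eqref{E:STATIC}, from $V(\infty)=(\omega^2-1)/a$, and from $\omega=W(0)e^{\mu(0)}$.

For $a\ge\underline a$, these estimates and the equations give a convergent subsequence in $\X\times(0,1)$ of any sequence of ground states. The limit has $A\ge1/9$, $f\ge0$ and $f(0)>0$. Hence $f>0$ and the limit is a ground state.
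\end{proof}

We turn to the Hessian. By~\eqref{E:METRIC} and~\eqref{E:RS}, a perturbation $u\in X$ changes $\log\sigma$ and $S$ by
\begin{equation}\label{E:DMETRIC}
\hs=-2\int_r^\infty\tilde r(hu_2+f'u_1')\,d\tilde r,\qquad
\hat S=\frac1r\int_0^r\sigma\big[(1-\tilde r^2U)\hs-2\tilde r^2U'fu_1\big]d\tilde r .
\end{equation}
Therefore
\begin{equation}\label{E:BILIN}
\langle L_+u,v\rangle=\langle L_-u,v\rangle+\int\big[2\sigma gU''u_1v_1+\hat S(hv_2+f'v_1')+\sigma\hs U'fv_1\big]r^2dr .
\end{equation}
For $v=u$ an integration by parts gives
\begin{equation}\label{E:HESS}
\langle L_+u,u\rangle=\langle L_-u,u\rangle+2\int\sigma\big[gU''u_1^2+\hs U'fu_1\big]r^2dr-\frac12\int\sigma(1-r^2U)\hs^2dr .
\end{equation}

\begin{lemma}\label{L:FRED}
The map $\Res:\X\times\R\to\Y$ is analytic, and $\G$ is open in its zero set. The operator $L_+:X\to X^*$ depends continuously on $(z,\omega)$. At a ground state, $L_\pm$ are coercive on $X$ up to compact operators, and $L_+:\X\to\Y$ is Fredholm of index zero with the same kernel as on $X$. Moreover
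\begin{equation}\label{E:NU}
n^u=n^-(L_+|_{X_0}),\qquad X_0:=\{u\in X:(\nabla Q,u)=0\}.
\end{equation}
\end{lemma}

\begin{proof}
For $z\in\X$ we have $f'\in Y_0$, and $rf$ is bounded. By~\eqref{E:METRIC}, the functions $\sigma$, $S$ and $S'=\sigma(2m/r^2-rU)$ depend analytically on $z$ in the supremum norm. So $\Res$ is analytic. The maps $u\mapsto\hs,\hat S$ are bounded from $X$ to $L^\infty$ and depend continuously on $z$. By~\eqref{E:BILIN}, so does $L_+$.

A zero of $\Res$ close to a ground state has $A>0$. It has $f>0$ on a large ball, and $U'-W^2>0$ outside this ball. By the maximum principle it is a ground state.

Eliminating the second component from $L_-$ leaves the operator $S(-\Delta+1-\omega^2)$, plus lower order terms whose coefficients vanish at infinity. So $L_-$ is coercive on $X$ up to a compact operator, and it is Fredholm of index zero from $\X$ to $\Y$. Next,
\[
(L_+-L_-)u=\big(2\sigma gU''u_1-\hat S\Delta f-r\hat S'\,f'/r+\sigma\hs U'f,\ \ \hat Sh\big).
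\]
By~\eqref{E:DMETRIC}, the $C^{1/2}$ norms of $\hs$, $\hat S$ and $r\hat S'$ are at most $C\|u\|_X$. Their coefficients decay exponentially, so these terms are compact from $X$ to $\Y$. The first term is compact both from $X$ to $X^*$ and from $\X$ to $\Y$. Elliptic regularity identifies the two kernels.

The operator $B=-J$ is a closed self-dual bijection from $L^2\times H^1\subset X^*$ onto $X$. By~\eqref{E:LMINUS}, $L_-\ge0$ and $\ker L_-=\R z$. The range of $L_-$ is thus the annihilator of $z$. Since $Jz=\nabla Q$, we get $\operatorname{Ran}(BL_-)=X_0$, and Proposition~\ref{P:LZ} gives~\eqref{E:NU}.
\end{proof}

The Newtonian limit is the Choquard equation
\begin{equation}\label{E:CHOQ}
-\Delta F+F+2\phi F=0,\qquad \Delta\phi=F^2,\qquad \phi(\infty)=0 .
\end{equation}
We quote two results about it. It has exactly one positive radial $H^1$ solution $F_0$, and $F_0$ minimizes the Hartree energy at fixed $L^2$ norm~\cite{Lieb}. The linearization $\Sigma_0$ at $F_0$ has trivial kernel on radial functions~\cite{Len}. Since $\langle\Sigma_0F_0,F_0\rangle<0$, the minimizing property gives $n^-(\Sigma_0)=1$.

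\begin{lemma}[The small amplitude limit]\label{L:SMALL}
There is $a_0>0$ such that $\G\cap\{a<a_0\}$ is a single analytic arc parametrized by $a\in(0,a_0)$. On this arc $\ker L_+=\{0\}$, $n^-(L_+)=1$, $dQ/da>0$ and $d\omega/da<0$.
\end{lemma}

\begin{proof}
In this proof we set $\varepsilon=1-\omega^2$, $y=\sqrt\varepsilon\,r$ and $(f,h)=\varepsilon(F,H)(y)$. By~\eqref{E:METRIC}, the quotients $(\sigma-1)/\varepsilon$ and $(S-1)/\varepsilon$ extend analytically to $\varepsilon=0$ as functions of $(\varepsilon,F,H)\in\R\times\X$. The equation $\Res=0$ becomes
\[
-y^{-2}(y^2SF')'+\varepsilon^{-1}\big(\sigma U'(\varepsilon^2F^2)-\omega^2/S\big)F=0,\qquad SH=\omega F .
\]
At $\varepsilon=0$ this is~\eqref{E:CHOQ} with $H=F$. Since $\Sigma_0$ is invertible, the implicit function theorem gives a locally unique analytic branch through $(F_0,F_0)$, on which $L_+$ is injective. Positivity of $F$ follows as in Lemma~\ref{L:FRED}. On this branch
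\[
a=\varepsilon\big(F_0(0)+O(\varepsilon)\big),\qquad Q=\sqrt\varepsilon\,\big((F_0,F_0)+O(\varepsilon)\big),
\]
with analytic remainders. This gives the signs of the derivatives.

Now take any sequence of ground states with $a\to0$. By Lemma~\ref{L:COMPACT}, $\varepsilon$ is comparable to $a$, and a subsequence of $(F,H)$ converges in $\X$ to a positive solution of the limit problem. This solution is $(F_0,F_0)$. So all ground states of small amplitude lie on the branch.

To compute the index, substitute $u_1=v_1(y)$ and $u_2=\omega u_1/S+\sqrt\varepsilon\,v_2(y)$ in~\eqref{E:HESS}. As a form in $v\in X$, the expression $\sqrt\varepsilon\,\langle L_+u,u\rangle$ converges in norm to
\[
\int\big[v_2^2+v_1'^2+(1+2\phi)v_1^2\big]y^2dy-\int\hs_0^2\,dy,\qquad \hs_0=-2\int_y^\infty\tilde yF_0v_1\,d\tilde y .
\]
The variation $\hat\phi$ of $\phi$ satisfies $(y\hat\phi)'=\hs_0$. So the limit equals $(v_2,v_2)+\langle\Sigma_0v_1,v_1\rangle$, which is nondegenerate and has index one.
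\end{proof}

We now augment the Hessian by a term that does not affect~\eqref{E:NU}. For $\tau\in\R$ let
\[
L_\tau u=L_+u+\tau(\nabla Q,u)\nabla Q .
\]

\begin{lemma}\label{L:KERNEL}
At every ground state $\dim\Z\le1$. Moreover $\ker L_\tau=\Z$ for all $\tau$ with at most one exception.
\end{lemma}

\begin{proof}
Let $u\in\Z$. Then $(\nabla M,u)=\omega(\nabla Q,u)=0$. So the variation of $2\sigma m$ in~\eqref{E:METRIC} can be written, like $\hs$, as an integral over $(r,\infty)$. By the exponential decay of the star,
\[
\sup_{r\ge R}\big(|\hs|+|\hat S|\big)\le o(1)\,\|u\|_{X(r>R)}\qquad\text{as }R\to\infty,
\]
uniformly in $u\in\Z$. Suppose that $u_1(R)=0$. Then $v=u\mathbf 1_{r>R}$ belongs to $X$, and~\eqref{E:BILIN} gives
\[
0=\langle L_+u,v\rangle\ge\big(1-\omega-o(1)\big)\|v\|_X^2 .
\]
For large $R$ this forces $u$, $\hs$ and $\hat S$ to vanish on $[R,\infty)$. The functions $(u_1,u_1',\hs,\hat S)$ solve a regular linear ODE system on $(0,\infty)$, and they determine $u_2$. Hence $u=0$. So the functional $u\mapsto u_1(R)$ is injective on $\Z$.

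Clearly $\ker L_\tau\cap X_0=\Z$. If $u\in\ker L_\tau$ and $v\in\ker L_{\tau'}$, the symmetry of $L_+$ gives $(\tau-\tau')(\nabla Q,u)(\nabla Q,v)=0$. This proves the second claim.
\end{proof}

Since whole arcs of exceptional stars have not been excluded, we must specify when a neutral mode is counted. The following definition uses no choice of coordinates.

\begin{definition}\label{D:NU}
Let $P\in\G$ be a point near which $\G$ is an embedded analytic arc. Consider analytic curves $\gamma(\theta)$ in $\X\times\R$ with $\gamma(0)=P$ and with $\gamma'(0)$ not tangent to the arc. The \emph{multiplicity} $\ell(P)$ is the supremum of the orders to which $\Res(\gamma(\theta))$ vanishes at $\theta=0$.

We call $P$ \emph{descending} if $\ell\ge3$ is odd and there is such a curve with
\[
\gamma'(0)=(Z,0),\quad Z\in\Z,\qquad \Res(\gamma(\theta))=\Res_0\theta^\ell+O(\theta^{\ell+1}),\qquad (\Res_0,Z)<0 .
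\]
We set $\nu=n^u+1$ at descending points and $\nu=n^u$ otherwise.
\end{definition}

\begin{lemma}\label{L:LOCAL}
Every $P_0\in\G$ has a neighbourhood in $\G$ consisting of $P_0$ and finitely many disjoint embedded analytic arcs that end at $P_0$, called \emph{half-branches}. On each half-branch $\ell$ is finite and constant. On each of them either $Q$ is constant, or $dQ\ne0$ everywhere and $\nu$ is constant. If $P_0$ is not exceptional, the neighbourhood is a single analytic arc on which $\ell=1$.
\end{lemma}

\begin{proof}
The subscript $0$ refers to $P_0$. Choose $\tau$ with $\ker L_\tau=\Z$ at $P_0$, and let $n_0=n^-(L_\tau)$ there. Replace $\omega$ by the variable
\[
s=\omega-\omega_0+\tau(Q-Q_0).
\]
Then $\Res=\nabla_z\mathcal F$, where
\[
\mathcal F(z,s)=M-M_0-(\omega_0+s)(Q-Q_0)+\frac\tau2(Q-Q_0)^2 ,
\]
and the Hessian of $\mathcal F(\cdot,s)$ is $L_\tau$.

On an arc of $\G$ parametrized by $s$ we have $L_\tau\frac{dz}{ds}=\nabla Q$. If $dQ/ds\neq0$, the splitting $X=X_0\oplus\R\frac{dz}{ds}$ is $L_\tau$-orthogonal, and $\langle L_\tau\frac{dz}{ds},\frac{dz}{ds}\rangle=dQ/ds$. By~\eqref{E:NU},
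\begin{equation}\label{E:SPLIT}
n^u=n^-(L_\tau)-[\,dQ/ds<0\,].
\end{equation}
Here a statement in brackets equals $1$ if it is true and $0$ otherwise.

If $P_0$ is not exceptional, then $L_\tau$ is invertible. Near $P_0$ the set $\G$ is then an analytic arc parametrized by $s$, and $n^-(L_\tau)=n_0$ on it. The kernel of $d\Res$ is the tangent line, so $\ell=1$. The lemma follows in this case. From now on let $\Z=\R Z_0$ at $P_0$, with $(Z_0,Z_0)=1$.

{\em Step 1: reduction.} Put $\xi=(z-z_0,Z_0)$ and $\zeta=\Res-(\Res,Z_0)Z_0$. By Lemma~\ref{L:FRED}, $L_\tau$ is an isomorphism between the orthogonal complements of $Z_0$ in $\X$ and in $\Y$. Hence $(\xi,s,\zeta)$ are analytic coordinates near $P_0$. Let $\Psi(\xi,s)$ be the restriction of $\mathcal F$ to the surface $\zeta=0$. On this surface $\Res=\Psi_\xi Z_0$, so locally
\[
\G=\{\zeta=0,\ \Psi_\xi=0\}.
\]
Differentiation gives $L_\tau\partial_\xi z=\Psi_{\xi\xi}Z_0$. Thus the splitting $X=Z_0^\perp\oplus\R\,\partial_\xi z$ is $L_\tau$-orthogonal. On $Z_0^\perp$ the form is nondegenerate with index $n_0$ at $P_0$, and this persists nearby. Therefore
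\begin{equation}\label{E:SCHUR}
n^-(L_\tau)=n_0+[\,\Psi_{\xi\xi}<0\,].
\end{equation}

{\em Step 2: $\Psi_\xi$ is not identically zero.} If $\Psi_\xi\equiv0$, then $\G$ is locally a disc. Otherwise, by the Weierstrass preparation theorem and Puiseux's theorem, it consists locally of $P_0$ and finitely many arcs. So the set $\G_2$ of points near which $\G$ is a disc is both open and closed in $\G$. If $\G_2$ were nonempty, $a$ would attain a minimum on it, by Lemmas~\ref{L:COMPACT} and~\ref{L:SMALL}. But the map $(a,W(0)):\G_2\to\R^2$ is continuous and injective, and hence open by invariance of domain. So $\G_2$ is empty.

A half-branch on which $Q$ is not constant has constant $s$ for at most one value of $\tau$. We now choose $\tau$ so as to avoid these finitely many values as well. Write
\begin{equation}\label{E:FACTOR}
\Psi_\xi=s^k\,\tilde\Psi,\qquad k\ge0,\qquad\tilde\Psi(\cdot,0)\not\equiv0 .
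\end{equation}
If $k>0$, the line $s=0$ contributes two half-branches, and $Q$ is constant on both. Every other half-branch is a graph $\xi=\xi_*(s)$ over $s>0$ or over $s<0$, given by a convergent Puiseux series. Shrink the neighbourhood. Then on each graph $dQ/ds$ vanishes either identically or nowhere, and near the graph
\begin{equation}\label{E:ORDER}
\Psi_\xi=\beta(\xi,s)\,\big(\xi-\xi_*(s)\big)^j,\qquad \beta\ne0,
\end{equation}
with a fixed integer $j\ge1$.

{\em Step 3: identification of $\ell$ and $\nu$.} Let $P$ lie on a half-branch, and let $j$ be the order to which $\Psi_\xi$ vanishes along that half-branch. A transversal curve inside the surface $\zeta=0$ shows that $\ell\ge j$. Conversely, suppose that $\Res(\gamma(\theta))=O(\theta^n)$ with $n\ge2$. Then $\zeta=O(\theta^n)$. So the projection of $\gamma$ to the $(\xi,s)$ plane is transversal to the half-branch, and $\Psi_\xi=O(\theta^n)$ along it. Hence $n\le j$, and $\ell=j$.

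Now let the half-branch be a graph with $\ell\ge3$ odd. At $P$ we have $d\Psi_\xi=0$, so $d\Res$ is not surjective and $P$ has a neutral mode $Z$. This mode is orthogonal to the range of $d\Res$. The vector $(Z,0)$ lies in the kernel of $d\Res$ and satisfies $ds=0$. It is therefore equal to $(Z,Z_0)\,\partial_\xi$, and $(Z,Z_0)\neq0$. The $\xi$-line through $P$ thus provides a curve with tangent $(Z,0)$ along which $\Res=O(\theta^\ell)$. For any such curve, \eqref{E:ORDER} and $\zeta=O(\theta^\ell)$ show that
\[
\Res_0\in\beta\,(Z,Z_0)^\ell Z_0+\operatorname{Ran}d\Res,\qquad\text{and so}\qquad (\Res_0,Z)=\beta\,(Z,Z_0)^{\ell+1}.
\]
Since $\ell+1$ is even, $P$ is descending exactly when $\beta<0$. Together with~\eqref{E:SPLIT} and~\eqref{E:SCHUR}, this shows that $\nu$ is constant on each half-branch on which $dQ\ne0$.
\end{proof}

\begin{lemma}[Jump lemma]\label{L:JUMP}
At every $P_0\in\G$ the half-branches of odd multiplicity can be grouped into pairs with the following property. Suppose that a curve passes through $P_0$ along a pair, and that $Q$ is constant on neither member. If $Q$ is monotone through $P_0$, then $\nu$ does not change. If $Q$ has an extremum at $P_0$, then either the turn is counter-clockwise and $\nu$ increases by one, or it is clockwise and $\nu$ decreases by one.
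\end{lemma}

\begin{proof}
We keep the notation of the preceding proof. Let $P_0$ be exceptional. On a graph of odd multiplicity, $\xi_*(s)$ is a strict local extremum of $\Psi(\cdot,s)$. We say that the graph has \emph{type} $e=0$ if this is a minimum and $e=1$ if it is a maximum. On each side of $s=0$, order these graphs by increasing $\xi$. Their types alternate. Pair the first with the second, the third with the fourth, and so on.

Fix a small $\xi_1>0$. For small $s\ne0$, the parity of the number of sign changes of $\Psi_\xi(\cdot,s)$ in $(-\xi_1,\xi_1)$ is determined by the signs of $\tilde\Psi(\pm\xi_1,0)$. So either no graph is left over, or the last one is left over on both sides.

If $k$ in~\eqref{E:FACTOR} is even, the two leftover graphs have the same type, determined by the sign of $\tilde\Psi(\xi_1,0)$. We pair them with each other. If $k$ is odd, the two halves of the line $s=0$ have odd multiplicity. We pair them with the leftover graphs, or with each other if there are none. Since $Q$ is constant on this line, nothing is claimed about those pairs.

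If $P_0$ is not exceptional, we pair its two half-branches and assign type $0$ to both.

Consider a paired half-branch on which $Q$ is not constant, and let $T(s)$ be the value of $\mathcal F$ on it. Then
\[
T(0)=0,\qquad T'(s)=-(Q-Q_0),\qquad T''(s)=-dQ/ds .
\]
So $T$ has the sign of $-dQ/ds$. By~\eqref{E:SPLIT}, \eqref{E:SCHUR} and Step 3 above,
\begin{equation}\label{E:KEY}
\nu=n_0+e-[\,T>0\,],\qquad \operatorname{sign}(Q-Q_0)=-\operatorname{sign}(sT).
\end{equation}
At equal charge, comparing $\omega$ is the same as comparing $s$. At an extremum we must therefore show that the two values of $\nu$ differ by one. We must also show that, at equal charge, the branch with the larger $\nu$ has the smaller $s$ at a maximum and the larger $s$ at a minimum.

{\em Case 1: the pair lies on opposite sides of $s=0$.} The two types agree. If $T$ has the same sign on both branches, then by~\eqref{E:KEY} the charge is monotone and $\nu$ is unchanged. Otherwise $Q$ has an extremum, and $\nu$ is larger by one on the branch with $T<0$. By~\eqref{E:KEY}, this branch has $s<0$ at a maximum and $s>0$ at a minimum.

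{\em Case 2: the pair lies on the same side.} Label the branch of type $0$ by $-$ and the branch of type $1$ by $+$. They are neighbouring extrema of $\Psi(\cdot,s)$, so
\[
T_-<T_+ .
\]
This inequality rules out the signs $T_+<0<T_-$, for which $\nu$ would jump by two. If $T_-<0<T_+$, then $Q$ is monotone and $\nu=n_0$ on both branches.

It remains to consider $T_-$ and $T_+$ of the same sign. Then $Q$ has an extremum and $\nu_+=\nu_-+1$. The difference $T_+-T_-$ is a positive Puiseux series that vanishes at $s=0$, so $s(Q_+-Q_-)<0$ for small $s$. Let $\varsigma=\operatorname{sign}(Q_\pm-Q_0)$. Both derivatives $dQ_\pm/ds$ have the sign of $\varsigma s$. Hence $Q_+(s_+)=Q_-(s_-)$ implies $\operatorname{sign}(s_+-s_-)=\varsigma$, which is the required inequality.
\end{proof}

\begin{lemma}[The large amplitude limit]\label{L:LARGE}
For each $\delta>0$, every ground state of sufficiently large amplitude has an interval $I$ in the variable $x$, of length at least $(1-\delta)a^2$, on which $|c-2|+|E-1|\le\delta$.
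\end{lemma}

\begin{proof}
By~\eqref{E:BOUNDS} we have $\dot g\ge-4$, $w\le2/g$ and $gw^2\le4/g$. Using (U2), choose $g_0$ such that $U'/U\le1/4$ on $[g_0,\infty)$. Where $g\ge g_0$,
\[
(\log r^2U)^{\textstyle\cdot}=2-2gw\,U'/U\ge1 .
\]
It takes an $x$-interval of length at least $(g-g_0)/4$ for $g$ to fall to $g_0$, and at that point $r^2U\le3/2$. Hence $r^2U\le\frac32e^{-(g-g_0)/4}$ wherever $g\ge g_0$.

Let $b=1/A\in[1,9]$. From~\eqref{E:STATIC} and~\eqref{E:RS} we get $\dot b=b(1-c+E+gw^2)$ and $\dot E=E(4-2c-2w)$. For large $g$ we conclude that $c=b+O(1/g)$ and
\begin{equation}\label{E:LV}
\dot b=b\big(1-b+E+O(1/g)\big),\qquad \dot E=E\big(4-2b+O(1/g)\big),
\end{equation}
with constants independent of the star.

As $x\to-\infty$ we have $(b,E)\to(1,0)$. Let $a$ be large. As long as $E\le1/10$ and $g\ge a^2/2$, system~\eqref{E:LV} gives $b\le6/5$ and $\dot E\ge E$. In the same range~\eqref{E:RIC} gives $(gw)^{\textstyle\cdot}\le E-gw/2$. Thus $\int E\,dx\le1/10$ and $\int gw\,dx\le1/5$ there. So $E$ reaches $1/10$ at a point $x_0$ where $g\ge a^2-1$.

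Without the error terms, \eqref{E:LV} is the Lotka--Volterra system that describes a static stiff fluid. The function $2b-4\log b+E-\log E$ is proper on the open quadrant, and its derivative along this system is $-2(b-2)^2$. By LaSalle's principle the hyperbolic sink $(2,1)$ attracts compact subsets of the quadrant uniformly. Given a small $\eta>0$, we can therefore find $x_*$ and $g_*$, independent of $a$, such that
\[
|c-2|+|E-1|\le\eta\qquad\text{on}\quad I=\{x\ge x_0+x_*:\ g\ge g_*\}.
\]
On $I$ we have $(gw)^{\textstyle\cdot}\le1+\eta-(2-\eta)gw$, and $0\le gw\le2$. At the left end of $I$ we have $g\ge a^2-1-4x_*$. Integrating $\dot g=-2gw$ over $I$, we obtain
\[
a^2-1-4x_*-g_*\le\frac{2(1+\eta)|I|+4}{2-\eta}.
\]
The lemma follows on taking $\eta$ small and then $a$ large.
\end{proof}

\section{Proofs of the main theorems}\label{S:PROOFS}

{\bf Proof of Theorem~\ref{T:INDEX}.}
{\em Part (i).} We argue as in~\cite{HL}, with primes now denoting $d/d\kappa$. Differentiation of $\Res=0$ gives $L_+z'=\omega'\nabla Q$.

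If $Q'\neq0$, the splitting $X=X_0\oplus\R z'$ is $L_+$-orthogonal and $\langle L_+z',z'\rangle=\omega'Q'$. By~\eqref{E:NU}, $n^-(L_+)=n^u+[\,\omega'Q'<0\,]$.

If $Q'=0$, then $\omega'\ne0$, and $X_0$ is the $L_+$-orthogonal complement of the null vector $z'$. Choose $\psi\notin X_0$. On the span of $z'$ and $\psi$ the form has signature $(1,1)$. Let $X_1$ be the $L_+$-orthogonal complement of this plane. Then $X_0=X_1\oplus\R z'$, and so $n^u=n^-(L_+|_{X_1})=n^-(L_+)-1$.

{\em Part (ii).} On the arc of Lemma~\ref{L:SMALL} we have $n^-(L_+)=i=1$.

{\em Part (iii).} Let $I$ be the interval of Lemma~\ref{L:LARGE}. For $\chi\in H^1_0(I)$ put
\[
\hs=(rS)^{-1/2}\chi,\qquad u=\Big(0,\ \frac{1}{2rh}\frac{d\hs}{dr}\Big).
\]
This choice is consistent with~\eqref{E:DMETRIC}, and the map $\chi\mapsto u$ is injective. By~\eqref{E:HESS},
\[
\langle L_+u,u\rangle=\int_I\Big[\frac{(\dot\chi-c\chi/2)^2}{4E}-\frac c2\chi^2\Big]dx
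\le\frac14\int_I\big[(1+C\delta)\dot\chi^2-(3-C\delta)\chi^2\big]dx .
\]
Counting the Dirichlet eigenvalues of $I$ gives $n^-(L_+)\ge(\sqrt3-C\delta)|I|/\pi-1$. By~\eqref{E:NU} we have $n^u\ge n^-(L_+)-1$. Since $\delta$ is arbitrary, the claim follows. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem~\ref{T:TPP}.}
By Lemma~\ref{L:COMPACT}, the set $\G\cap\{a\ge a_0/2\}$ has a locally finite cover by small neighbourhoods of the kind given by Lemma~\ref{L:LOCAL}. Take their centres as vertices. Then $\G$ becomes a locally finite graph whose edges are analytic arcs. By Lemma~\ref{L:SMALL}, exactly one edge has a free end, at which $a\to0$. All other ends of edges are vertices.

The multiplicity and $\nu$ were defined without reference to coordinates. By Lemma~\ref{L:LOCAL}, the multiplicity is therefore constant on each edge. On each edge either $Q$ is constant, or $Q$ is strictly monotone and $\nu$ is constant.

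Keep only the edges of odd multiplicity, and join them at the vertices according to Lemma~\ref{L:JUMP}. Each end at a vertex is joined to exactly one other end, so these edges form chains with no edge in common. The small amplitude edge has multiplicity one and carries the only free end. Its chain can neither close up nor terminate, and so it consists of infinitely many distinct edges. Only finitely many edges meet any set $\{a\le\bar a\}$. Hence $a\to\infty$ along the chain. We take this chain as our curve, and we let $\mathcal D$ be the set of parameters of its vertices.

{\em Part (i).} This follows from Lemma~\ref{L:JUMP} and $dM=\omega\,dQ$. At a non-exceptional star the only pair is the arc itself, and $\nu=n^u$. This proves the last sentence of the theorem as well.

{\em Part (iii).} Theorem~\ref{T:INDEX}(iii) gives $n^u\to\infty$, and hence $\nu\to\infty$. By part (i), $M$ is not strictly monotone on any half-line. Since $M$ is continuous, every half-line contains a local extremum.

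{\em Part (ii).} For small $\kappa$ the mass increases and $\nu=0$. So $\kappa_1>0$, and $\kappa_1<\infty$ by part (iii). Part (i) gives $0\le n^u\le\nu=0$ on $(0,\kappa_1)\setminus\mathcal D$. By~\eqref{E:NU}, $n^u$ is lower semicontinuous, so it vanishes on all of $(0,\kappa_1]$. If $\kappa_1$ is a strict local maximum, then $\nu$ changes by one there, and it cannot become negative. \hfill$\Box$

\section{Absence of exceptional stars for generic potentials}\label{S:GEN}

The point is that a neutral mode always responds to some monomial added to the potential.

\begin{lemma}\label{L:MOMENT}
Let $u$ be a neutral mode of a ground state, and define
\[
M_k(z)=\frac12\int\sigma f^{2k}r^2dr .
\]
Then $(\nabla M_k,u)\ne0$ for some $k\ge2$.
\end{lemma}

\begin{proof}
Let $\Gamma(r)=\int_0^r\sigma\hs\,\tilde r^2d\tilde r$. Integration by parts gives
\[
(\nabla M_k,u)=k\int_0^\infty g^{k-1}f\,\big(\sigma r^2u_1-\Gamma f'\big)\,dr .
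\]
Suppose that this vanishes for all $k\ge2$. Since $g$ is strictly decreasing, the Weierstrass approximation theorem implies $\sigma r^2u_1=\Gamma f'$. Expanding this identity at the origin, we find
\[
u_1(0)=0,\qquad \Delta u_1(0)=\tfrac23\,\hs(0)\,\Delta f(0).
\]
On the other hand, the linearization of the last equation in~\eqref{E:STATIC}, evaluated at $r=0$, now reads $\Delta u_1(0)=2\hs(0)W(0)^2a$. Since $\Delta f(0)\le0$, the two formulas force $\hs(0)=0$. So $u$ changes neither $a$ nor $W(0)$. Uniqueness for the linearized regular initial value problem gives $u=0$, a contradiction.
\end{proof}

\noindent
{\bf Proof of Theorem~\ref{T:GEN}.}
Assumption (U1) clearly holds for $U_\alpha$. Let $\tilde U=U_\alpha-U$. The function $\log\tilde U$ is convex in $\log g$, and $\tilde U\le\delta\cosh\sqrt g$. Hence
\[
g\,\tilde U'(g)/\tilde U(g)\le\log\tilde U(eg)-\log\tilde U(g)=O(\sqrt g)\qquad\text{as }g\to\infty,
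\]
and (U2) follows.

For $k\ge2$ let $\mathcal E_k$ be the set of $\alpha$ for which some ground state has a neutral mode $u$ with $(\nabla M_k,u)\ne0$. It is the projection of a Borel subset of a Polish space, and is therefore measurable. By Lemma~\ref{L:MOMENT} it suffices to show that each $\mathcal E_k$ is a null set.

Fix all coefficients except $\alpha_k$. For given $z$ the function $\sigma$ does not depend on the potential, so $\partial_{\alpha_k}\Res=\nabla M_k/(2k)!$. Consider the triples $(z,\omega,\alpha_k)$ such that $(z,\omega)$ is a ground state and the full derivative of $\Res$ is surjective. By Lemma~\ref{L:FRED} they form a two-dimensional analytic manifold.

The range of the partial derivative $d_{(z,\omega)}\Res$ is the orthogonal complement of $\Z$, and $\dim\Z\le1$. So a star with a neutral mode $u$ satisfying $(\nabla M_k,u)\ne0$ lies on this manifold. Pairing the linearized equation with $u$ shows that it is a critical point of the projection to $\alpha_k$. By Sard's theorem, every section of $\mathcal E_k$ in the direction of $\alpha_k$ is null. By Fubini's theorem, so is $\mathcal E_k$.

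For $\alpha\notin\bigcup_k\mathcal E_k$, Lemma~\ref{L:LOCAL} shows that $\G$ is a one-dimensional analytic manifold. The curve of Theorem~\ref{T:TPP} is then its small amplitude component, and $\nu=n^u$ on it. The mass is a nonconstant analytic function on this component, so its extrema are strict. The remaining assertions follow from Theorem~\ref{T:TPP}. \hfill$\Box$

\end{document}
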